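\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Le}{L_\epsilon}
\newcommand{\Oe}{\Omega_\epsilon}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Xin}{X^{\rm in}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\begin{document}
\title[A bed of immersed elastic filaments]{A bed of immersed elastic filaments: well-posedness and convergence to the Brinkman-elastica model}
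\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ inextensible elastic filaments of radius $\ep$, clamped to a wall and immersed in a 3D Stokes fluid. The filaments are coupled to the fluid through the full slender body boundary value problem. In the critical regime $N\sim|\log\ep|$, we prove that the dynamics converge at rate $N^{-1/2}$ to the Brinkman-elastica model of Stein and Shelley, in which resistive force theory is coupled to the flow generated by a continuum of filaments. The deformation and the forcing may be large. Convergence and the absence of contact hold for as long as the Lagrangian map of the continuum bed remains bi-Lipschitz. We also prove well-posedness for the $N$-filament free boundary problem and for the continuum model, whose solutions are global for nearly straight, weakly forced beds.
\end{abstract}

\maketitle
\tableofcontents

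\section{Introduction}
We study a bed of $N$ inextensible elastic filaments which are clamped to a flat wall and move in a 3D Stokes fluid. Ciliary carpets and microtubule beds are the motivating examples. Each filament has unit length, radius $0<\ep\ll1$ and centerline $X(s,t)$, and it acts on the fluid through the force density
\begin{equation}\label{eq:force}
f=-X_{ssss}+(\tau X_s)_s+g(X_s),\qquad |X_s|=1 .
\end{equation}
The first two terms describe an Euler-Bernoulli beam with tension $\tau$. The last is a prescribed forcing. For instance, $g(X_s)=g_0-\alpha X_s$ combines gravity with a compressive follower force.

For one filament there is a hierarchy of rules for turning $f$ into a velocity. The simplest is \emph{resistive force theory} \cite{GH}, which after a rescaling of time by $|\log\ep|$ reads
\begin{equation}\label{eq:RFT}
X_t=\M(X_s)f,\qquad \M(X_s)=\frac1{4\pi}({\bf I}+X_s\otimes X_s).
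\end{equation}
Its PDE theory is developed in \cite{MO,AO}. At the other end is the \emph{slender body boundary value problem} of Mori, Ohm and Spirn \cite{MOS1,MOS2}, in which the Stokes equations are solved exactly outside the 3D filament. Ohm \cite{OhmFBP} proved that the resulting free boundary problem for one closed filament is well-posed on an $\ep$-dependent time interval. In \cite{Ohm}, which is our starting point, Ohm replaces the fluid problem by its principal part and shows that the resulting curve evolution is globally well-posed and converges to \eqref{eq:RFT} as $\ep\to0$.

Resistive force theory neglects the flow induced by the filament, since a filament moving at unit speed exerts a force of size only $|\log\ep|^{-1}$. A bed, however, drives a flow of size $N/|\log\ep|$, so \eqref{eq:RFT} must be corrected at leading order once $N\sim|\log\ep|$. Stein and Shelley \cite{SS} proposed the correction. Starting from the slender body boundary value problem for many filaments, they formally derived a continuum system, the \emph{Brinkman-elastica model}. Their argument assumes that the bed is described by a smooth invertible Lagrangian map and that each filament obeys resistive force theory in the averaged flow. The model has been used for ciliary pumping and flow rectification \cite{SS}, and a variant describes cytoplasmic streaming \cite{Swirl}.

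We have two goals. (I.) We solve the exact free boundary problem for $N\sim|\log\ep|$ filaments on time intervals independent of $N$ and $\ep$, and show that the filaments do not touch. (II.) We prove that this evolution converges to the Brinkman-elastica model on the whole lifespan of the latter. To our knowledge this is the first rigorous derivation of a continuum model for an assembly of flexible filaments from the Stokes equations.

\subsection{The force-to-velocity map}
Let $\Omega=\{x\in\R^3:x_3>0\}$ and $I=[0,1]$. A \emph{bed} over a subset of the wall $\p\Omega$ is a family of curves $X(a)=X(a,\cdot)\in H^2(I;\R^3)$, labeled by their anchor points $a$, with
\[
|X_s|=1,\qquad X(a,0)=a,\qquad X_s(a,0)=e_3 .
\]
We denote by $|X|_\star$ the largest $\lambda$ such that, for all $a,b,s,s'$,
\begin{equation}\label{eq:star}
|X(a,s)-X(b,s')|\ge\lambda(|a-b|+|s-s'|),\qquad X(a,s)\cdot e_3\ge\lambda s .
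\end{equation}

Let $X$ be a bed over a set $A_N$ of $N$ points. The filaments occupy the set $\Sigma$ of points of $\Omega$ within distance $\ep$ of the curves, a union of tubes with hemispherical tips. The fluid occupies $\Oe=\Omega\setminus\overline\Sigma$. For $x$ near the curve $X(a)$, let $X(a,\sfs(x))$ be the closest point on it. Given a family $V=(V(a))_{a\in A_N}$, we write $V\circ\sfs$ for the function $x\mapsto V(a,\sfs(x))$. With $\Le=|\log\ep|$, the slender body free boundary problem is
\begin{equation}\label{eq:FBP}
\begin{gathered}
-\Delta u+\nabla p=0,\quad \div u=0\quad\text{in }\Oe,\qquad u=0\quad\text{on }\p\Omega,\\
u=X_t\circ\sfs\quad\text{on }\p\Sigma,\qquad
\int_0^{2\pi}(2\mathcal E(u)-p{\bf I})\mathbf n\,\mathcal J_\ep\,d\theta=\Le^{-1}f .
\end{gathered}
\end{equation}
Here $f$ is given by \eqref{eq:force}, $\mathcal E$ is the symmetric gradient, $\mathbf n$ points into the filament, and $\mathcal J_\ep\,d\theta\,ds$ is the surface element. The factor $\Le^{-1}$ is the time rescaling used in \eqref{eq:RFT}. The end $s=1$ is free and carries only the fluid traction on the tip.

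We work with the weak form of \eqref{eq:FBP}. Let $\cH$ be the space of families $V(a)\in H^1(I;\R^3)$ vanishing at $s=0$, and let $\cH^2$ consist of those with $V\in H^2$ and $V_s=0$ at $s=0$. For functions of $s$, $\nm\cdot$ and $\ip{\cdot,\cdot}$ refer to $L^2(I)$. For families, $L^2$-based norms and inner products are summed over the labels in $\ell^2$, while $\nm\cdot_{L^1}$, $\nm\cdot_\infty$ and $\nm\cdot_{C^1}$ are maxima over the labels.

\begin{definition}[Resistance form]\label{def:R}
For $V\in\cH$, let $u_V\in\dot H^1_0(\Omega)$ equal $V\circ\sfs$ in $\Sigma$ and solve the Stokes equations in $\Oe$. We set
\[
\cR_X(V,\Phi)=\Le\int_{\Oe}2\mathcal E(u_V):\mathcal E(u_\Phi)\,dx,\qquad |V|_X=\cR_X(V,V)^{1/2}.
\]
A solution of \eqref{eq:FBP} on $[0,T]$ is a bed $X\in H^1_tH^2_s\cap L^\infty_tH^3_s$, with a tension $\tau\in L^\infty_tL^2_s$ and bounded dissipation $D(t)=|X_t|_X^2$, such that for a.e.\ $t$
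\begin{equation}\label{eq:weak}
\cR_X(X_t,\Phi)+\ip{X_{ss},\Phi_{ss}}+\ip{\tau X_s,\Phi_s}=\ip{g(X_s),\Phi}\qquad\forall\,\Phi\in\cH^2 .
\end{equation}
The fluid velocity is $u=u_{X_t}$.
\end{definition}

Up to the factor $\Le$, the form $\cR_X$ represents the inverse of the slender body Neumann-to-Dirichlet map of the whole bed.

\subsection{Main theorem statements}
Fix $\beta>0$, $g\in C^1(\R^3;\R^3)$, and a probability measure $\rho$ on the wall with bounded density and compact support $A$. For every large $N$ we are given a radius $\ep=\ep_N$ and a set $A_N\subset A$ of $N$ anchors, with empirical measure $\mu_N$. Writing $\beta_N=N/\Le$ and $d_\infty$ for the $\infty$-Wasserstein distance, we assume that for a fixed $K$,
\begin{equation}\label{eq:hyp}
\min_{a\ne b\in A_N}|a-b|\ge K^{-1}N^{-1/2},\qquad d_\infty(\mu_N,\rho)+|\beta_N-\beta|\le KN^{-1/2}.
\end{equation}
For example, take $\ep=e^{-N/\beta}$, cut a square into $N$ rectangles of equal area and comparable sides, and put an anchor anywhere in the middle half of each. The initial datum is a bed $\Xin$ over $A$ such that $a\mapsto\Xin(a)\in H^4(I)$ is Lipschitz, $\Xin_{ss}=\Xin_{sss}=0$ at $s=1$, and $|\Xin|_\star>0$.

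The Brinkman-elastica model for a bed $Y$ over $A$ is
\begin{equation}\label{eq:BE}
\begin{gathered}
Y_t-U(Y)=\M(Y_s)f,\qquad f=-Y_{ssss}+(\tau Y_s)_s+g(Y_s),\\
-\Delta U+\nabla p=\beta\int_A\int_I f(a,s)\,\delta_{Y(a,s)}\,ds\,d\rho(a),\qquad \div U=0\quad\text{in }\Omega,
\end{gathered}
\end{equation}
with $U\in\dot H^1_0(\Omega)$, and with $Y_{ss}=Y_{sss}=0$ and $\tau=0$ at $s=1$. Substituting $f=\M^{-1}(Y_t-U(Y))$ in the second line gives an anisotropic Brinkman equation. By a solution on $[0,T]$ we mean
\[
Y\in C\big(A;L^2_tH^4_s\cap H^1_tL^2_s\big),\qquad \tau\in C\big(A;L^2_tH^1_s\big),\qquad \inf_{t\le T}|Y(t)|_\star>0 .
\]

\begin{theorem}[Well-posedness of the continuum model]\label{thm:BE}
System \eqref{eq:BE} with initial datum $\Xin$ has a unique solution on a maximal interval $[0,T^*)$, $T^*>0$. It is Lipschitz in $a$, and if $T^*<\infty$ then $\liminf_{t\to T^*}|Y(t)|_\star=0$. Moreover, there is $\delta_0=\delta_0(\beta,\rho)>0$ such that $T^*=\infty$ whenever
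\begin{equation}\label{eq:small}
\nm g_{C^1(\{|x|\le1\})}+\sup_a\nm{\Xin_{ss}(a)}+\sup_{a\ne b}\frac{\nm{\Xin_{ss}(a)-\Xin_{ss}(b)}}{|a-b|}\le\delta_0 .
\end{equation}
\end{theorem}

Our main result is the following. It involves no smallness assumption.

\begin{theorem}[Convergence to Brinkman-elastica dynamics]\label{thm:main}
Let $T<T^*$. For all large $N$, the free boundary problem \eqref{eq:FBP} has a solution $X^N$ on $[0,T]$ with initial datum $\Xin|_{A_N}$, unique among solutions with $\nm{X_s}_{H^2}+D\le\exp(N^{1/4})$. The filaments stay separated, $|X^N(t)|_\star\ge|Y(t)|_\star-o(1)$ uniformly in $t$, and
\begin{equation}\label{eq:rate}
\max_{a\in A_N}\Big(\nm{X^N(a)-Y(a)}_{L^\infty_tH^2_s}+\nm{X^N_t(a)-Y_t(a)}_{L^2_tL^2_s}\Big)\le CN^{-1/2}
\end{equation}
with $C$ independent of $N$. The fluid velocity $u^N$ converges to $U$ weakly in $L^2_t\dot H^1_0(\Omega)$ and strongly in $L^2_tL^2_{\rm loc}$, and
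\begin{equation}\label{eq:diss}
\int_0^T\!\!\int_{\Oe}2|\mathcal E(u^N)|^2\longrightarrow\int_0^T\!\!\int_\Omega2|\mathcal E(U)|^2+\beta\int_0^T\!\!\int_A\ip{\M(Y_s)f,f}\,d\rho .
\end{equation}
\end{theorem}

The last term in \eqref{eq:diss} is the energy dissipated close to the filaments, which $U$ does not see. The theorem concerns ordered beds in the critical regime. We do not treat $N\gg|\log\ep|$ or entangled configurations, and we do not know whether $T^*$ can be finite.

\subsection{Connection with earlier work}
The scaling $N\sim|\log\ep|$ is the classical critical scaling for cylindrical obstacles \cite{CM,Allaire}. Hadr\'e and H\"ofer \cite{HH1,HH2} recently treated the homogenization of Stokes flow past slender bodies and thin trusses. In these works the obstacles do not move. H\"ofer, Prange and Sueur \cite{HPS} treat the dynamics of a fixed number of rigid filaments, which decouple in the limit. For inertial rigid spheres, H\"ofer, Mecherbet and Schubert \cite{HMS} derive the monokinetic Vlasov-Stokes system, which is the closest analogue of Theorem \ref{thm:main} that we know. A formal Darcy-type model for arrays of strings is given in \cite{KWOC}, and a single open filament in planar Stokes flow is studied in \cite{Zhou}.

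We borrow several ideas: the comparison of the slender body problem with an explicit potential \cite{MOS1,HPS}, energy estimates that eliminate the tension \cite{Koiso,Oelz,AO,Ohm}, and the joint control of particle spacing and $d_\infty$ in mean-field limits \cite{Hauray,HMS}. Three further difficulties have to be overcome.

First, the tubes make sense only while the curvature is much smaller than $1/\ep$, and the bending energy does not control this. We bound $D$ instead. The tension is critical in that estimate, as it is for resistive force theory \cite{Ohm}, and produces a factor $\exp(C\int\nm\tau_\infty^2dt)$. The energy bounds the exponent only by $CN$, which permits growth like a power of $1/\ep$. We show that the forces depend on the label in a Lipschitz way, and a chaining argument then lowers the exponent to $C\log^2N$.

Second, the tension responds instantly to the flow, so the mean-field coupling is not small on short time intervals. We use its positivity to get a mean square estimate, and its smoothing in the label to pass to each filament.

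Third, the error \eqref{eq:rate} is as large as the distance between filaments and cannot exclude contact. We therefore also prove that differences of neighboring filaments converge to solutions of the linearized continuum model.

\section{Resistance bounds}\label{sec:R}
Throughout, $\lambda>0$ is fixed, $N$ is large, and
\[
B=\exp(N^{1/4}).
\]
We write $C$ and $c_0$ for positive constants independent of $N$. They may depend on the data, on $\lambda$, and later on a time horizon $T$. We write $P$ for $N^C$ and $Q$ for $B^C$. All of these may change from line to line. Since $\Le\simeq N$, we have $\ep^\alpha Q\to0$ for every $\alpha>0$. A bed over $A_N$ is \emph{admissible} if $|X|_\star\ge\lambda$ and $\nm{X_s}_{H^2}\le B^2$.

\subsection{Preliminaries}
If $W=W_s=0$ at $s=0$, then $\nm W_{H^2}\le C\nm{W_{ss}}$ and
\begin{equation}\label{eq:interp}
\nm{W_s}^2\le C\nm W\nm{W_{ss}},\qquad \nm W_{C^1}\le C\nm W^{1/4}\nm{W_{ss}}^{3/4}.
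\end{equation}
If $W=X-X'$ is the difference of two beds over the same set, then
\begin{equation}\label{eq:Lip}
\big||X|_\star-|X'|_\star\big|\le\nm W_{\rm Lip}:=\sup_a\nm{W_s(a)}_\infty+\sup_{a\ne b}\frac{\nm{W(a)-W(b)}_\infty}{|a-b|}.
\end{equation}
Over $A_N$ we have $\nm W_{\rm Lip}\le CN^{1/2}\nm W_{C^1}$.

Let $G$ be the Stokes Green's function of $\Omega$. It is symmetric and nonnegative definite, and it vanishes on the wall. By the explicit image formula \cite{Blake}, $G(x,y)=G_0(x-y)+G_1(x,y)$, where $G_0(z)=(8\pi|z|)^{-1}({\bf I}+z\otimes z/|z|^2)$ and $|\nabla^kG_1|\le C_k|x-y^*|^{-1-k}$. Here $y^*$ is the mirror image of $y$. Thus $|\nabla^kG|\le C_k|x-y|^{-1-k}$, and
\begin{equation}\label{eq:Gdiff}
|G(x,y)-G(x',y')|\le C(|x-x'|+|y-y'|)\big(|x-y|^{-2}+|x'-y'|^{-2}\big).
\end{equation}
Indeed, use the mean value theorem if the displacement is less than half of $\max(|x-y|,|x'-y'|)$, and bound the two terms separately otherwise.

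Let $\mu$ be $\mu_N$ or $\rho$, and let $\nm\cdot_\mu$ and $\ip{\cdot,\cdot}_\mu$ refer to $L^2(\mu;L^2(I))$. By \eqref{eq:hyp} and the boundedness of the density of $\rho$,
\begin{equation}\label{eq:count}
\int_{0<|b-a|<\ell}|a-b|^{-\alpha}\,d\mu(b)\le C_\alpha\ell^{2-\alpha},\qquad a\in\operatorname{supp}\mu,\quad0\le\alpha<2 .
\end{equation}
If $|X|_\star\ge\lambda$ and $a\ne b$, Schur's test bounds the following kernels as operators on $L^2(I)$:
\begin{equation}\label{eq:Schur}
\big\lVert|X(a,s)-X(b,s')|^{-1}\big\rVert\le C\log\Big(2+\frac1{|a-b|}\Big),\qquad
\big\lVert|X(a,s)-X(b,s')|^{-2}\big\rVert\le\frac C{|a-b|}.
\end{equation}
Define the interaction operator and, for $\mu=\mu_N$, the approximate force-to-velocity map by
\[
\cG_Xf(a,s)=\int_{b\ne a}\int_IG(X(a,s),X(b,s'))f(b,s')\,ds'\,d\mu(b),\qquad \cL_X=\M(X_s)+\beta_N\cG_X .
\]
We abbreviate $[f]_a=\nm{f(a)}+\nm f_\mu$.

\begin{lemma}[Interaction operator]\label{lem:G}
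If $|X|_\star\ge\lambda$, then $\nm{\cG_Xf(a)}\le C\nm f_\mu$. The form $\ip{\cG_Xf,f}_\mu$ is nonnegative if $\mu=\rho$, and is at least $-CN^{-1}\log N\nm f_\mu^2$ if $\mu=\mu_N$. Consequently $\cL_X$ is invertible and $[\cL_X^{\pm1}f]_a\le C[f]_a$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:count}, \eqref{eq:Schur} and Cauchy-Schwarz. Positivity for $\rho$ is that of $G$. For $\mu_N$ we use Onsager's smearing argument. Extend $G$ by zero, and let $G^\delta$ be its average over balls of radius $\delta=N^{-2}$ in both variables. Then $G^\delta$ is nonnegative definite and $|G^\delta|\le C/(\delta+|x-y|)$, so its diagonal terms $a=b$ contribute at most $CN^{-1}\log N\nm f_\mu^2$. For $a\ne b$ we have $|G^\delta-G|\le C\delta N$. Since $\M\ge(4\pi)^{-1}{\bf I}$, the operator $\cL_X$ is coercive on $L^2(\mu_N;L^2)$. The bound on a single filament follows from $f=\M^{-1}(\cL_Xf-\beta_N\cG_Xf)$.
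\end{proof}

\subsection{Tube estimates}
Let $X$ be admissible, and let $\Sigma^r$ be the set of points of $\Omega$ within distance $r$ of the curves. Let $S=\Sigma^{2\ep}\setminus\overline\Sigma$ be the shell around the filaments, and let $\chi$ be a cutoff in the distance which equals $1$ on $\Sigma$ and $0$ outside $\Sigma^{2\ep}$. Continue each curve past $s=1$ by a straight segment, and choose a parallel orthonormal normal frame $\nu_1,\nu_2$, so that $|\p_s\nu_j|\le|X_{ss}|$. Put $\nu_\theta=\cos\theta\,\nu_1+\sin\theta\,\nu_2$.

Because $|X|_\star\ge\lambda$ and $\ep\nm{X_{ss}}_\infty\to0$, the chart
\[
\Psi_a(s,y)=X(a,s)+y_1\nu_1(s)+y_2\nu_2(s)
\]
maps the $3\ep$-neighborhood of $I\times\{0\}$ in $\{s>0\}$ onto the component of $\Sigma^{3\ep}$ around $X(a)$. It preserves the distance to the centerline and sends $\{s=0\}$ into the wall. On sets of diameter $O(\ep)$, its gradient is within $o(1)$ of a fixed rotation. In this chart $\sfs=\min(s,1)$. We also write $y=x-X(a,\sfs(x))$, and note that $\nabla\sfs=X_s/(1-y\cdot X_{ss})$ where $\sfs<1$, and that $x_3\ge\lambda\sfs(x)/2$. This subsection uses admissibility only through these facts.

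\begin{lemma}[Trace and divergence]\label{lem:tube}
For $v\in\dot H^1_0(\Omega)$,
\begin{equation}\label{eq:trace}
\ep^{-2}\nm v_{L^2(\Sigma^{2\ep})}^2\le CN\nm{\nabla v}_{L^2(\Omega)}^2,\qquad
\ep^{-2}\nm v_{L^2(S)}^2+\ep^{-1}\nm v_{L^2(\p\Sigma)}^2\le CN\nm{\nabla v}_{L^2(\Oe)}^2 .
\end{equation}
For each $\varpi\in L^2(\Oe)$ there is $v\in\dot H^1_0(\Omega)$, vanishing in $\Sigma$, with $\div v=\varpi$ in $\Oe$ and $\nm{\nabla v}_{L^2}\le CN^{1/2}\nm\varpi_{L^2}$.
\end{lemma}

\begin{proof}
Let $dm=\ep^{-2}1_{\Sigma^{2\ep}}dx$. For $x\in\Sigma^{2\ep}$ we have $\int|x-x'|^{-1}dm(x')\le CN$: the tube containing $x$ contributes $C\Le$, and the others contribute $CN$ by \eqref{eq:count}. By Schur's test,
\[
\Big|\int v\cdot\varphi\,dm\Big|^2\le\nm{\nabla v}_{L^2}^2\iint\frac{|\varphi(x)||\varphi(x')|}{4\pi|x-x'|}\,dm\,dm\le CN\nm{\nabla v}_{L^2}^2\nm\varphi_{L^2(m)}^2,
\]
which gives the first bound.

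Next we cut each shell into cells. Let $\varphi_0,\dots,\varphi_{k_*}$ be the hat functions of the uniform grid on $I$ with $k_*=\lfloor1/\ep\rfloor$, regarded as functions of $\sfs(x)$, and let $S_k=S\cap\{\varphi_k>0\}$. After scaling by $1/\ep$, each cell is the image of one of three fixed Lipschitz domains under a map whose gradient is within $o(1)$ of a rotation. Hence the Poincar\'e and trace inequalities hold on the scaled cells with uniform constants. So does Bogovskii's theorem that $\div$ has a bounded right inverse from mean-zero $L^2(S_k)$ to $H^1_0(S_k)$ \cite[Section III.3]{Galdi}, because the pulled-back divergence is a small perturbation of $\div$.

Let $v_k$ be the mean of $v$ over $S_k$ for $k\ge1$, let $v_0=0$, and put $\bar v=\sum v_k\varphi_k$. Poincar\'e's inequality gives
\[
\nm{\nabla\bar v}_{L^2(\Sigma^{2\ep})}+\ep^{-1}\nm{v-\bar v}_{L^2(S)}\le C\nm{\nabla v}_{L^2(S)}.
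\]
Reflect $v-\bar v$ radially across $\p\Sigma$, cut it off at $|y|=\ep/2$, and add $\bar v$. This extends $v|_{\Oe}$ to $\Omega$ with gradient bounded by $C\nm{\nabla v}_{L^2(\Oe)}$. The first bound, applied to the extension, and the trace inequality on the cells give the second bound.

For the last claim, extend $\varpi$ by zero and solve $\div v=\varpi$ in $\dot H^1_0(\Omega)$ with $\nm{\nabla v}_{L^2}\le C\nm\varpi_{L^2}$ \cite[Section IV.3]{Galdi}. The function $\varpi'=\div(\chi v)$ is supported in $S$. On each filament put
\[
m_k=\int(\varphi_0+\dots+\varphi_k)\varpi'=-\int\chi v\cdot\nabla(\varphi_0+\dots+\varphi_k),
\]
so that $m_{-1}=m_{k_*}=0$. Let $\psi_k$ be the indicator of $S_k\cap S_{k+1}$, normalized to have integral one. The functions $\varphi_k\varpi'-m_k\psi_k+m_{k-1}\psi_{k-1}$ are supported in $S_k$, have mean zero, and sum to $\varpi'$. Since the gradient in $m_k$ is supported on one grid interval, $\sum\nm{m_k\psi_k}_{L^2}^2\le C\ep^{-2}\nm v^2_{L^2(\Sigma^{2\ep})}$. Solving cell by cell gives $v'\in H^1_0(S)$ with $\div v'=\varpi'$. By \eqref{eq:trace}, $(1-\chi)v+v'$ has the required properties.
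\end{proof}

In $\Sigma$, the gradient of $u_V$ is the rank one matrix $V_s\otimes\nabla\sfs$, so $\nabla u_V:\nabla u_\Phi^{\rm T}=\div u_V\div u_\Phi$ there. These two expressions also have the same integral over $\Omega$, and hence over $\Oe$, where the second vanishes. Therefore
\begin{equation}\label{eq:Korn}
\cR_X(V,\Phi)=\Le\int_{\Oe}\nabla u_V:\nabla u_\Phi\,dx .
\end{equation}
Since $u_V$ minimizes the Dirichlet integral, Lemma \ref{lem:tube} shows that every $z\in\dot H^1_0(\Omega)$ which equals $V\circ\sfs$ in $\Sigma$ satisfies
\begin{equation}\label{eq:compete}
\nm{\nabla u_V}_{L^2(\Oe)}\le\nm{\nabla z}_{L^2(\Oe)}+CN^{1/2}\nm{\div z}_{L^2(\Oe)} .
\end{equation}

\begin{lemma}[Basic resistance bounds]\label{lem:basic}
Let $X,X'$ be admissible and $V,\Phi\in\cH$. Then
\begin{equation}\label{eq:basic}
c_0\nm V\le|V|_X\le CN(\nm V+\ep\nm{V_s}),\qquad |V|_{X'}\le P|V|_X .
\end{equation}
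If $\nm V_{H^1}\le Q$, and $v\in\dot H^1_0(\Omega)$ is divergence free with $\nm{\nabla v}_{L^2(\Sigma)}+\ep^{-1}\nm{v-V\circ\sfs}_{L^2(\Sigma)}\le\ep Q$, then
\begin{equation}\label{eq:replace}
\Big|\Le\int_\Omega\nabla v:\nabla u_\Phi\,dx-\cR_X(V,\Phi)\Big|\le\ep Q\nm{\Phi_s}.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound is \eqref{eq:trace}. The upper bound is \eqref{eq:compete} with $z=\chi\,V\circ\sfs$, using $\ep|V(1)|^2\le\nm V^2+\ep^2\nm{V_s}^2$ on the tips. To compare two beds, transplant $\chi u_V$ from $X$ to $X'$ through the charts, and use \eqref{eq:trace} and \eqref{eq:compete}.

For \eqref{eq:replace}, extend $v-V\circ\sfs$ out of $\Sigma$ by radial reflection and a cutoff, and correct the divergence by Lemma \ref{lem:tube}. This gives $z$ with $\nm{\nabla z}_{L^2}\le\ep Q$ such that $v-z-u_V$ is divergence free and vanishes in $\Sigma$. Its gradient is then orthogonal to $\nabla u_\Phi$. The terms left over, namely the pairing of $z$ with $u_\Phi$ and the integral over $\Sigma$, are bounded by $\ep Q\nm{\Phi_s}$.
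\end{proof}

\subsection{Dependence on the curves}
The energy estimates of Section \ref{sec:WP} control the velocity only in $H^2$. We therefore need a bound in which the displacement does not appear in $C^2$.

\begin{lemma}[Shape dependence]\label{lem:shape}
Let $X,X'$ be admissible, and let $W=X-X'$ satisfy $\nm W_{C^1}\le N^{-1}$. For $V,\Phi\in\cH^2$,
\[
|\cR_X(V,\Phi)-\cR_{X'}(V,\Phi)|\le P\nm W_{C^1}|V|_X|\Phi|_X+\ep Q\nm{W_{ss}}\big(\nm{V_{ss}}|\Phi|_X+\nm{\Phi_{ss}}|V|_X\big).
\]
\end{lemma}

\begin{proof}
Normalizing $|V|_X=|\Phi|_X=1$ and polarizing, we may take $\Phi=V$. Let $X^\theta$, $0\le\theta\le1$, be the bed whose tangent is the normalization of $X'_s+\theta W_s$. Then $|X^\theta|_\star\ge\lambda/2$ and $\nm{X^\theta_s}_{H^2}\le Q$, so the previous subsection applies to $X^\theta$. The velocity $Z=\p_\theta X^\theta$ satisfies $Z_s\cdot X^\theta_s=0$, $\nm Z_{C^1}\le C\nm W_{C^1}$ and $\nm{Z_{ss}}\le Q\nm{W_{ss}}$.

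On the $3\ep$-neighborhood of each curve of $X^\theta$ define
\[
\xi^\theta=Z(\sfs)+\sfs\,\omega\times y,\qquad \omega=X^\theta_s(1)\times Z_s(1),
\]
and set $\xi^\theta=0$ on the wall. By \eqref{eq:star}, \eqref{eq:hyp} and $x_3\ge c_0\sfs$, this field has Lipschitz constant at most $P\nm W_{C^1}$. Extend it to $\Omega$ by McShane's formula. Along its flow in $\theta$ we have $\frac d{d\theta}|y|^2=2y\cdot(\xi^\theta-Z(\sfs))=0$, so the flow carries tubes exactly onto tubes.

The flow does not preserve $\sfs$. Differentiating $y\cdot X^\theta_s(\sfs)=0$ gives, where $\sfs<1$,
\[
\frac{d\sfs}{d\theta}=j^\theta:=\frac{y\cdot\Xi(\sfs)}{1-y\cdot X^\theta_{ss}(\sfs)},\qquad \Xi(s)=Z_s+s\,X^\theta_s\times\omega .
\]
By the choice of $\omega$, $\Xi$ vanishes at $s=1$ as well as at $s=0$. The formula is therefore also valid on the tips, and $\zeta^\theta=\chi j^\theta V_s(\sfs)$ belongs to $\dot H^1_0(\Omega)$. Since $|y|\le2\ep$ on its support and $\nm{X^\theta_{ss}}_{H^1}\le Q$,
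\[
\nm{\nabla\zeta^\theta}_{L^2}\le\ep Q\nm{W_{ss}}\nm{V_{ss}} .
\]

Let $\Theta_{\theta'}$ be the flow map from parameter $\theta+\delta$ to parameter $\theta'$, and let $u$ be the field $u_V$ for $X^\theta$. Then
\[
z=u\circ\Theta_\theta+\int_\theta^{\theta+\delta}\zeta^{\theta'}\circ\Theta_{\theta'}\,d\theta'
\]
equals $V\circ\sfs$ in the tubes of $X^{\theta+\delta}$. For small $|\delta|$ we have $|\nabla\Theta_\theta-{\bf I}|\le|\delta|P\nm W_{C^1}$. Inserting $z$ in \eqref{eq:compete} shows that $|V|_{X^\theta}$ is Lipschitz in $\theta$, with
\[
\Big|\frac d{d\theta}|V|_{X^\theta}\Big|\le P\nm W_{C^1}|V|_{X^\theta}+\ep Q\nm{W_{ss}}\nm{V_{ss}} .
\]
Multiply by $2|V|_{X^\theta}$, use $|V|_{X^\theta}\le P|V|_X$, and integrate in $\theta$.
\end{proof}

\subsection{Main operator decomposition}
We now show that the exact fluid force obeys the approximate law $V=\cL_Xf$. The errors are small compared with the spacing $N^{-1/2}$ on every filament.

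\begin{proposition}[Decomposition]\label{prop:decomp}
Let $X$ be admissible and $V\in\cH$. There are $f,q,r\in L^2$, depending measurably on $(X,V)$, such that
\[
\cR_X(V,\Phi)=\ip{f,\Phi}+\ip{q,\Phi_s}\quad\forall\,\Phi\in\cH,\qquad V=\cL_Xf+r,
\]
with $\nm q\le\ep^{1/2}\nm V_{H^1}$ and $\nm{r(a)}\le CN^{-3/4}[V]_a+B^{-1}\nm V_{H^1}$ for each $a\in A_N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a single layer potential.} Let $\phi$ be a family supported in $[\delta,1-\delta]$, with $\delta^{-1}+\nm\phi_{C^1}\le Q$. Put
\[
w(x)=\Le^{-1}\sum_{b\in A_N}\int_I\fint G\big(x,X(b,s')+\ep\nu_\theta(b,s')\big)\phi(b,s')\,d\theta\,ds',\qquad \cK\phi=w\circ X .
\]
We claim that $\cK\phi\in\cH$, that $\nm{\cK\phi}_{H^1}\le Q$, and that
\begin{align}
|\cR_X(\cK\phi,\Phi)-\ip{\phi,\Phi}|&\le\ep Q\nm{\Phi_s},\label{eq:K1}\\
\nm{(\cK\phi-\cL_X\phi)(a)}&\le CN^{-3/4}\nm{\phi(a)}+B^{-2}.\label{eq:K2}
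\end{align}

Let $\eta=B^{-k}$ with $k$ large but fixed, so that $\eta\le\delta/2$ and $\eta\nm{X_{ss}}_\infty\le1/4$. Take $x=X(a,s)+y\in\Sigma$ with $s=\sfs(x)$. We call the contribution of $G_0$ from $b=a$ and $|s'-s|<\eta$ the \emph{near part} of $w$. The rest has gradient at most $Q$ at $x$. The near part vanishes unless $s\in[\delta/2,1-\delta/2]$. In that case write $s'=s+\sigma$, and compare $z'=x-X(a,s')-\ep\nu_\theta(s')$ with its value on the tangent cylinder, $z=y-\sigma X_s(a,s)-\ep\nu_\theta(s)$. We have $|z-z'|\le\nm{X_{ss}}_\infty(\sigma^2+\ep|\sigma|)\le|z|/2$, so
\[
|\nabla G_0(z')\phi(a,s')-\nabla G_0(z)\phi(a,s)|\le Q\big(|z|^{-1}+\ep|z|^{-2}\big).
\]
The $\sigma$-integral of the right side is at most $Q\ep/|y-\ep\nu_\theta|$.

A uniform layer on an infinite straight cylinder has no velocity gradient inside:
\begin{equation}\label{eq:cyl}
\int_\R\fint\nabla G_0(z)\,d\theta\,d\sigma=0\qquad\text{for }|y|<\ep .
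\end{equation}
To see this, identify the normal plane with $\mathbb C$. The $\sigma$-integral is the gradient of a constant coefficient combination of $\log|\zeta|$ and the real and imaginary parts of $\zeta/\bar\zeta$, evaluated at $\zeta=y-\ep e^{i\theta}$. The average of $\log|\zeta|$ is $\log\ep$. The average of $\zeta/\bar\zeta=e^{i\theta}(\ep e^{i\theta}-y)/(\ep-\bar ye^{i\theta})$ is zero by Cauchy's theorem. Truncating \eqref{eq:cyl} to $|\sigma|<\eta$ costs at most $Q$. Averaging over $\theta$, we conclude that
\[
|\nabla w(x)|\le Q\log\frac{2\ep}{\ep-|y|}\qquad\text{in }\Sigma .
\]

Thus $\nm{\cK\phi}_{C^1}\le Q$, and $|w-\cK\phi\circ\sfs|\le\ep Q$ in $\Sigma$. So \eqref{eq:replace} applies with $v=w$ and $V=\cK\phi$. By \eqref{eq:trace}, $w$ solves a Stokes problem in $\Omega$ whose forcing has norm at most $Q$ in $(\dot H^1_0)'$. Its pressure $\varpi$ then satisfies $\nm\varpi_{L^2}\le Q$. Testing with $u_\Phi$ gives
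\[
\Le\int_\Omega\nabla w:\nabla u_\Phi=\ip{\phi,\Phi}+\Le\int_\Sigma\varpi\div u_\Phi=\ip{\phi,\Phi}+O(\ep Q\nm{\Phi_s}),
\]
which proves \eqref{eq:K1}.

For \eqref{eq:K2} take $y=0$. The filaments $b\ne a$ contribute $\beta_N\cG_X\phi+O(\ep Q)$. By Schur's test, the part $b=a$, $|\sigma|>\eta$ has $L^2$ norm at most $C\Le^{-1}\log(1/\eta)\nm{\phi(a)}$. On $|\sigma|<\eta$ we discard $G_1$ and replace $z'$ and $\phi(a,s')$ by $z$ and $\phi(a,s)$. This costs $\eta Q$ with $Q$ independent of $k$, which is at most $B^{-3}$ for large $k$. Finally,
\[
\int_{-\eta}^\eta\fint G_0(\sigma X_s+\ep\nu_\theta)\,d\theta\,d\sigma=\log(\eta/\ep)\,\M(X_s)+O(1).
\]
Since $\Le^{-1}\log(1/\eta)\le CN^{-3/4}$, we obtain \eqref{eq:K2}.

\emph{Step 2: iteration.} By homogeneity assume $\nm V_{H^1}=1$, and put $V^0=V$. Suppose $V^k\in\cH$ and $\nm{V^k}_{H^1}\le Q$. The operator $\cG_X$ maps $L^2$ to $H^1$ with norm at most $P$, so $\cL_X^{-1}V^k=\M^{-1}(V^k-\beta_N\cG_X\cL_X^{-1}V^k)$ is bounded by $Q$ in $H^1$. Cutting off and mollifying, we find $\phi^k$ as in Step 1 with $\nm{\phi^k-\cL_X^{-1}V^k}\le B^{-2}$. Set $V^{k+1}=V^k-\cK\phi^k$. Then $\nm{V^{k+1}}_{H^1}\le Q$, and Lemma \ref{lem:G} and \eqref{eq:K2} give
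\[
[V^{k+1}]_a\le CN^{-3/4}[V^k]_a+CB^{-2}.
\]
After five steps, $\nm{V^5}=N^{1/2}\nm{V^5}_{\mu_N}\le CN^{-13/4}\nm V_{\mu_N}+PB^{-2}$. By \eqref{eq:K1} and \eqref{eq:basic},
\[
\Big|\cR_X(V,\Phi)-\sum_{k<5}\ip{\phi^k,\Phi}\Big|\le CN^2\nm{V^5}\nm\Phi+\ep Q\nm{\Phi_s}.
\]
Hence, for $\Phi$ supported on the filament $a$,
\[
|\cR_X(V,\Phi)-\ip{\cL_X^{-1}V,\Phi}|\le\alpha_a\nm\Phi+\ep Q\nm{\Phi_s},\qquad \alpha_a=CN^{-3/4}[V]_a+PB^{-2}.
\]
Represent this functional in the Hilbert norm $(\alpha_a^2\nm\Phi^2+\ep^2Q^2\nm{\Phi_s}^2)^{1/2}$. It then takes the form $\ip{r'(a),\Phi}+\ip{q(a),\Phi_s}$, with $\nm{r'(a)}\le2\alpha_a$ and $\nm{q(a)}\le2\ep Q$, and this representation is measurable in $(X,V)$. Take $f=\cL_X^{-1}V+r'$ and $r=-\cL_Xr'$.
\end{proof}

\section{Well-posedness and energetics}\label{sec:WP}
In this section all solutions of \eqref{eq:FBP} are understood to be admissible at each time and to satisfy $D\le B$.

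\subsection{Tension estimates}
Let $F(\Phi)=\ip{n,\Phi_s}$ be a bounded functional on $\cH$. The beam equation
\begin{equation}\label{eq:beam}
\ip{X_{ss},\Phi_{ss}}+\ip{\tau X_s,\Phi_s}+F(\Phi)=0\qquad\forall\,\Phi\in\cH^2
\end{equation}
says that $X_{sss}=\tau X_s+n$ and $X_{ss}(1)=0$. Dotting with $X_{ss}$ and with $X_s$ gives $\p_s|X_{ss}|^2=2X_{ss}\cdot n$ and $\tau=-|X_{ss}|^2-X_s\cdot n$. Thus the tension is explicit:
\begin{equation}\label{eq:tau}
\tau=\cT_X[n]:=2\int_s^1X_{ss}\cdot n\,ds'-X_s\cdot n,\qquad \nm{X_{ss}}_\infty\le2\nm n_{L^1}.
\end{equation}
Suppose $F=F^0-\ip{\tilde g,\cdot}$, where $|\tilde g|\le C$ and $|F^0(\Phi)|^2\le D_0|\Phi|^2_{X'}$ for some admissible $X'$. Then $\nm n\le P(1+D_0)^{1/2}$ by \eqref{eq:basic}, and so
\begin{equation}\label{eq:H3}
\nm\tau+\nm{X_s}_{H^2}\le P(1+D_0).
\end{equation}
In particular, the bound $\nm{X_s}_{H^2}\le B^2$ is automatic when $D_0\le B$.

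For two beds with difference $W=X-X'$, inextensibility gives $(X_s+X'_s)\cdot W_s=0$. Consequently
\begin{equation}\label{eq:convex}
X'_s\cdot W_s=-\tfrac12|W_s|^2,\qquad \ip{\tau X_s-\tau'X'_s,W_s}=\tfrac12\ip{(\tau+\tau')W_s,W_s}.
\end{equation}

\subsection{Local well-posedness}
\begin{lemma}[Local existence]\label{lem:local}
Let $X^0$ be admissible with $|X^0|_\star\ge2\lambda$. Suppose it satisfies \eqref{eq:beam} with $F=F^0-\ip{g(X^0_s),\cdot}$, where $|F^0(\Phi)|^2\le D_0|\Phi|_{X^0}^2$ and $D_0\le B/2$. Then there is a solution starting from $X^0$ on an interval $[0,t_0]$, $t_0=1/Q$, with
\[
D\le D_0+1,\qquad \int_0^{t_0}\nm{X_{tss}}^2\,dt\le D_0+1 .
\]
\end{lemma}

The lemma applies to $\Xin|_{A_N}$ with $\tau=0$, $F^0=\ip{g(\Xin_s)-\Xin_{ssss},\cdot}$ and $D_0=CN$. It also applies to a solution at almost every time, with $D_0=D(t)$ and $\lambda$ halved.

\begin{proof}
We use minimizing movements with a time step $\delta$, taken small for fixed $N$. Write $|\cdot|_k=|\cdot|_{X^k}$ and $g^k=g(X^k_s)$. Given $X^k$, let $X^{k+1}$ minimize
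\[
\frac1{2\delta}|X-X^k|_k^2+\frac12\nm{X_{ss}}^2-\ip{g^k,X}
\]
among beds over $A_N$. A minimizer exists by the direct method. Put $V^{k+1}=(X^{k+1}-X^k)/\delta$ and $D_{k+1}=|V^{k+1}|_k^2$, with $X^{-1}=X^0$ and $V^0=0$. Varying the unit tangent shows that $X^{k+1}$ satisfies \eqref{eq:beam} with a tension $\tau^{k+1}$ and with $F=F^{k+1}-\ip{g^k,\cdot}$, where $F^{k+1}=\cR_{X^k}(V^{k+1},\cdot)$.

Assume inductively that $D_j\le D_0+1$ and $\nm{X^j-X^0}_{C^1}\le1/(2N)$ for $j\le k$. Then these $X^j$ are admissible, by \eqref{eq:Lip} and \eqref{eq:H3}. We first bound $D_{k+1}$ crudely. Let $W=X^{k+1}-X^k$. Compare $X^{k+1}$ with $X^k$ in the minimization, and evaluate $\ip{X^k_{ss},W_{ss}}$ using the equation for $X^k$ and \eqref{eq:convex}. With \eqref{eq:basic} and \eqref{eq:interp} this gives
\[
\frac1{2\delta}|W|_k^2+\frac12\nm{W_{ss}}^2\le Q\nm{W_s}_\infty^2+Q|W|_k\le\frac12\nm{W_{ss}}^2+Q|W|_k^2+Q|W|_k .
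\]
For small $\delta$ it follows that $D_{k+1}\le Q$, and then $\nm{\tau^{k+1}}\le Q$.

Now subtract the equations for $X^{k+1}$ and $X^k$, and test with $V^{k+1}$. By \eqref{eq:convex},
\[
D_{k+1}+\delta\nm{V^{k+1}_{ss}}^2=F^k(V^{k+1})-\frac\delta2\ip{(\tau^{k+1}+\tau^k)V_s^{k+1},V_s^{k+1}}+\ip{g^k-g^{k-1},V^{k+1}} .
\]
Lemma \ref{lem:shape} gives
\[
2F^k(V^{k+1})\le D_k+|V^{k+1}|_{k-1}^2\le D_k+D_{k+1}+\delta Q\nm{V^k}_{C^1}+\delta\ep Q\nm{V^k_{ss}}\nm{V^{k+1}_{ss}} .
\]
Since $\nm{V^j}_{C^1}\le Q\nm{V^j_{ss}}^{3/4}$, Young's inequality yields
\[
D_{k+1}+\tfrac32\delta\nm{V^{k+1}_{ss}}^2\le D_k+\tfrac12\delta\nm{V^k_{ss}}^2+\delta Q .
\]
Summing, $D_{k+1}+\delta\sum_{j\le k+1}\nm{V^j_{ss}}^2\le D_0+(k+1)\delta Q$. This closes the induction as long as $(k+1)\delta\le t_0=1/Q$.

The piecewise affine interpolants are bounded in $L^\infty_tH^3_s\cap H^1_tH^2_s$. As $\delta\to0$, a subsequence converges in $C_tH^2_s$, with the velocities converging weakly in $L^2_tH^2_s$ and the tensions weakly-$*$ in $L^\infty_tL^2_s$. By Lemma \ref{lem:shape} the resistance forms converge in norm on $\cH^2$, uniformly in time. The limit therefore satisfies \eqref{eq:weak}, and the bounds follow by lower semicontinuity.
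\end{proof}

Given a splitting $\tau=\tau_1+\tau_2$ of the tension of a solution, we write
\[
\vartheta(t)=\nm{\tau_1}_\infty^2+\nm{\tau_2}_{L^1}^4 .
\]
The choice $\tau_1=0$ gives $\vartheta\le Q$.

\begin{lemma}[Difference of solutions]\label{lem:unique}
Let $X,X'$ be solutions with $W=X-X'$ and $\nm W_{C^1}\le N^{-1}$. Then $e=|W|_X^2$ satisfies $\dot e+\nm{W_{ss}}^2\le me$, where
\[
m=C(\vartheta+\vartheta')+P\big(1+(D')^{4/5}+\nm{X_t}_{C^1}\big)+\ep Q\big(\nm{X_{tss}}^2+\nm{X'_{tss}}^2\big).
\]
In particular, solutions with the same initial datum coincide.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:shape}, $e$ is absolutely continuous and
\[
\dot e\le2\cR_X(W_t,W)+P\nm{X_t}_{C^1}e+\ep Q\nm{X_{tss}}\nm{W_{ss}}e^{1/2}.
\]
Subtracting the two equations \eqref{eq:weak} and testing with $W$ gives
\[
\cR_X(W_t,W)+\nm{W_{ss}}^2=(\cR_{X'}-\cR_X)(X'_t,W)-\tfrac12\ip{(\tau+\tau')W_s,W_s}+\ip{g(X_s)-g(X'_s),W}.
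\]
We use \eqref{eq:interp} and $\nm W^2\le Ce$. By Lemma \ref{lem:shape}, the first term on the right is at most
\[
P(D')^{1/2}e^{5/8}\nm{W_{ss}}^{3/4}+\ep Q\nm{W_{ss}}\big(\nm{X'_{tss}}e^{1/2}+\nm{W_{ss}}\big).
\]
The tension $\tau$ contributes at most $C\nm{\tau_1}_\infty e^{1/2}\nm{W_{ss}}+C\nm{\tau_2}_{L^1}e^{1/4}\nm{W_{ss}}^{3/2}$, and likewise for $\tau'$. The last term is at most $Ce^{3/4}\nm{W_{ss}}^{1/2}$. Young's inequality gives the claim. Since $m$ is integrable and $W$ is continuous in $C^1$, uniqueness follows from Gr\"onwall's inequality.
\end{proof}

\subsection{Energetics}
Testing \eqref{eq:weak} with $X_t$ removes the tension and gives
\[
\frac12\frac d{dt}\nm{X_{ss}}^2+D=\ip{g(X_s),X_t}\le CN^{1/2}D^{1/2}.
\]
Hence a solution on $[0,T']\subset[0,T]$ starting from $\Xin|_{A_N}$ satisfies
\begin{equation}\label{eq:energy}
\int_0^{T'}D\,dt\le CN .
\end{equation}

\begin{lemma}[Control of the dissipation]\label{lem:D}
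Such a solution also satisfies
\[
\operatorname*{ess\,sup}_{[0,T']}D+\int_0^{T'}\nm{X_{tss}}^2\,dt\le P\exp\Big(C\int_0^{T'}\vartheta\,dt\Big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:unique} to $X$ and $X(\cdot+\delta)$, divide by $\delta^2$, and let $\delta\to0$. We have $W/\delta\to-X_t$ in $L^2_tH^2_s$. So $e/\delta^2\to D$ in $L^1_t$, boundedly by \eqref{eq:basic}, while $m$ converges in $L^1_t$. For a.e.\ $t_1<t_2$ we obtain
\[
D(t_2)+\int_{t_1}^{t_2}\nm{X_{tss}}^2\le D(t_1)+\int_{t_1}^{t_2}\Big(C\vartheta+P\big(1+D^{4/5}+\nm{X_t}_{C^1}\big)+\ep Q\nm{X_{tss}}^2\Big)D .
\]
The last term is absorbed on the left because $D\le B$. By \eqref{eq:interp}, $P\nm{X_t}_{C^1}D\le\frac14\nm{X_{tss}}^2+PD^{9/5}$. By Lemma \ref{lem:local} and uniqueness, $D(t_1)\le CN$ for small $t_1$. Therefore
\[
1+D(t)+\frac12\int_0^t\nm{X_{tss}}^2\le\Upsilon(t):=CN+\int_0^t\big(C\vartheta D+P(1+D)^{9/5}\big).
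\]
It follows that $\frac d{dt}\Upsilon^{1/5}\le C\vartheta\Upsilon^{1/5}+P(1+D)$. Gr\"onwall's inequality and \eqref{eq:energy} conclude the proof.
\end{proof}

\section{Convergence to Brinkman-elastica dynamics}\label{sec:conv}

\subsection{Setup}
Fix $T<\infty$ and $\lambda<|\Xin|_\star$. We call a solution of \eqref{eq:FBP} on $[0,T']\subset[0,T]$ \emph{controlled} if it starts from $\Xin|_{A_N}$, is admissible at each time, and satisfies
\[
\operatorname*{ess\,sup}_{[0,T']}D+\int_0^{T'}\nm{X_{tss}}^2\,dt\le B .
\]
For such a solution, apply Proposition \ref{prop:decomp} with $V=X_t$ at a.e.\ time to obtain $f,q,r$. Put
\[
n=\int_s^1(f-g(X_s))\,ds',\qquad \tau_1=\cT_X[n],\qquad \tau_2=\cT_X[q],\qquad \tilde q=q+\tau_2X_s .
\]
By \eqref{eq:tau}, $\tau=\tau_1+\tau_2$, and $\nm{\tau_2}+\nm{\tilde q}\le\ep^{1/2}Q\nm{X_t}_{H^1}$. Each filament then satisfies
\begin{equation}\label{eq:sys}
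X_{sss}=\tau_1X_s+n+\tilde q,\qquad X_{ss}(1)=0,\qquad X_t=\M(X_s)f+h,
\end{equation}
where $h=\beta_N\cG_Xf+r$. A solution of \eqref{eq:BE} satisfies the same system with $\tau_1=\tau$, $\tilde q=0$ and $h=\beta\cG_Yf$. This allows us to treat the two cases together.

\begin{lemma}[Energy bound for each filament]\label{lem:each}
A controlled solution satisfies $\nm{\tilde q}_{L^2_tL^2_s}\le\ep^{1/3}$ and, for every $a\in A_N$,
\begin{equation}\label{eq:each}
\nm{X_{ss}(a)}_{L^\infty_tL^2_s}+\nm{X_t(a)}_{L^2_tL^2_s}+\nm{f(a)}_{L^2_tL^2_s}\le C,\qquad \nm{r(a)}_{L^2_tL^2_s}\le CN^{-3/4}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\tilde q$ is immediate. By \eqref{eq:basic} and \eqref{eq:energy}, $\int\nm{X_t}_{\mu_N}^2dt\le C$. Since $f=\cL_X^{-1}(X_t-r)$, Lemma \ref{lem:G} and Proposition \ref{prop:decomp} give $\nm{h(a)}\le CN^{-3/4}\nm{X_t(a)}+e(t)$, where $\nm e_{L^2_t}\le C$. Testing \eqref{eq:weak} with $X_t$ on the filament $a$ alone gives
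\[
\frac12\frac d{dt}\nm{X_{ss}}^2+\ip{\M^{-1}(X_t-h),X_t}=\ip{g(X_s),X_t}-\ip{q,X_{st}} .
\]
The second term on the left is at least $c_0\nm{X_t(a)}^2-Ce^2$, and the last term has time integral $o(1)$. This bounds $X_{ss}(a)$ and $X_t(a)$. The bounds on $f(a)$ and $r(a)$ follow.
\end{proof}

A solution of \eqref{eq:BE} satisfies \eqref{eq:each} by definition, with $r=0$ and a constant depending on the solution.

\subsection{Energy bound for the difference of two curves}
Let $X,X'$ now denote two single curves satisfying \eqref{eq:sys} and \eqref{eq:each}. Either both belong to controlled solutions, possibly with different $N$, or both belong to solutions of \eqref{eq:BE}. Write $W=X-X'$, $\hat f=f-f'$, $\hat h=h-h'$ and $\hat q=\tilde q-\tilde q'$, and put
\begin{gather*}
\Lambda(t)=\nm g_{C^1(\{|x|\le1\})}+\nm f+\nm{f'}+\nm{X_t}+\nm{X'_t},\\
\mathsf d(X,X')=\nm W_{L^\infty_tH^2_s}+\nm{W_t}_{L^2_tL^2_s}+\nm{\hat f}_{L^2_tL^2_s}.
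\end{gather*}
By \eqref{eq:each}, $\nm\Lambda_{L^2_t}\le C$.

\begin{lemma}[Two curves]\label{lem:two}
We have $\nm{W_t}\le C(\nm{\hat f}+\Lambda\nm{W_{ss}})+\nm{\hat h}$ and
\begin{equation}\label{eq:two}
\frac d{dt}\nm{W_{ss}}^2+c_0\nm{\hat f}^2\le C\Lambda^2\nm{W_{ss}}^2+C\Lambda\nm{W_{ss}}\nm{\hat h}-2\ip{\hat f,\hat h}+2\nm{\hat q}\nm{W_{st}} .
\end{equation}
The last term is absent for solutions of \eqref{eq:BE}.
\end{lemma}

\begin{proof}
Let $\hat n=n-n'$ and $\hat\tau=\tau_1-\tau'_1$. Subtracting the two systems gives
\begin{equation}\label{eq:diffsys}
\begin{gathered}
W_{sss}=\tau'_1W_s+\hat\tau X_s+\hat n+\hat q,\qquad
\hat\tau=\cT_X[\hat n]+2\int_s^1W_{ss}\cdot n'\,ds'-W_s\cdot n',\\
W_t=\M(X_s)\hat f+(\M(X_s)-\M(X'_s))f'+\hat h .
\end{gathered}
\end{equation}
The last line gives the bound on $W_t$, and also $\ip{\hat f,W_t}\ge(4\pi)^{-1}\nm{\hat f}^2-C\Lambda\nm{W_{ss}}\nm{\hat f}+\ip{\hat f,\hat h}$. The functions $\tau'_1,\hat\tau,n',\hat n$ vanish at $s=1$, and \eqref{eq:tau} gives
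\begin{equation}\label{eq:taudiff}
\nm{\tau'_1}_{H^1}+\nm{n'}_{H^1}\le C\Lambda,\qquad \nm{\hat\tau}_{H^1}+\nm{\hat n}_{H^1}\le C(\nm{\hat f}+\Lambda\nm{W_{ss}}).
\end{equation}
Multiply the first equation of \eqref{eq:diffsys} by $W_{st}$ and integrate by parts. Inextensibility gives
\begin{equation}\label{eq:inext}
X_s\cdot W_{st}=-W_s\cdot X'_{st},
\end{equation}
and therefore
\[
\frac12\frac d{dt}\nm{W_{ss}}^2+\ip{\hat f,W_t}=\ip{g(X_s)-g(X'_s)+(\tau'_1W_s)_s,W_t}-\ip{(\hat\tau W_s)_s,X'_t}-\ip{\hat q,W_{st}} .
\]
For solutions of \eqref{eq:BE}, where $W\in L^2_tH^4_s\cap H^1_tL^2_s$, this identity is justified by mollifying in time. By \eqref{eq:taudiff}, the first two terms on the right are at most $C\Lambda\nm{W_{ss}}(\nm{W_t}+\nm{\hat f}+\Lambda\nm{W_{ss}})$. Young's inequality gives \eqref{eq:two}.
\end{proof}

We only use the discrete case for two beds of sizes $N\le N'\le2N$. The last term of \eqref{eq:two} then has time integral at most $\ep^{1/4}$, where $\ep=\ep_N$. Gr\"onwall's inequality gives
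\begin{equation}\label{eq:twoG}
\sup_{[0,t]}\nm{W_{ss}}^2+\int_0^t\big(\nm{\hat f}^2+\nm{W_t}^2\big)\le C\Big(\nm{W_{ss}|_{t=0}}^2+\int_0^t\nm{\hat h}^2+\ep^{1/4}\Big),
\end{equation}
and the term $\ep^{1/4}$ is absent for solutions of \eqref{eq:BE}.

\begin{lemma}[Lipschitz dependence on the label]\label{lem:lip}
Let $X$ be a controlled solution or a solution of \eqref{eq:BE}. Then
\begin{equation}\label{eq:lip}
\mathsf d(X(a),X(b))\le C|a-b|,\qquad \big||X(t)|_\star-|X(t')|_\star\big|\le C|t-t'|^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W=X(a)-X(b)$ with $a\ne b$, so that $\nm W_\infty\le|a-b|+\nm{W_{ss}}$. By \eqref{eq:Gdiff} and \eqref{eq:Schur},
\begin{equation}\label{eq:J}
\nm{\hat h}\le CJ(t)(|a-b|+\nm{W_{ss}})+e(t),\qquad J=\int_{c\ne a,b}\Big(\frac1{|a-c|}+\frac1{|b-c|}\Big)\nm{f(c)}\,d\mu(c).
\end{equation}
Here $e=0$ for \eqref{eq:BE}. In the discrete case $e$ collects $r(a)$, $r(b)$ and the two terms $c\in\{a,b\}$, which are bounded by $CN^{-1}\log N\nm{f(c)}$. Thus $\nm e_{L^2_t}\le CN^{-3/4}\le CN^{-1/4}|a-b|$. Minkowski's inequality, \eqref{eq:count} and \eqref{eq:each} give $\nm J_{L^2_t}\le C$. The first bound now follows from \eqref{eq:twoG} and Gr\"onwall's inequality.

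By \eqref{eq:interp}, this bound implies $\nm{W(t)-W(t')}_{C^1}\le C|t-t'|^{1/8}|a-b|$. In the same way, \eqref{eq:each} implies $\nm{X(a,t)-X(a,t')}_{C^1}\le C|t-t'|^{1/8}$. The second bound follows from \eqref{eq:Lip}.
\end{proof}

\subsection{A uniform lifespan}
We can now show that a controlled solution can fail to continue only through a loss of separation.

\begin{proposition}[Continuation]\label{prop:life}
For large $N$ there is a controlled solution on an interval $[0,t_N]$, where either $t_N=T$ or $|X(t_N)|_\star=\lambda$. It satisfies
\begin{equation}\label{eq:improved}
\operatorname*{ess\,sup}_{[0,t_N]}\big(D+\nm{X_s}_{H^2}\big)+\int_0^{t_N}\nm{X_{tss}}^2\,dt\le\exp(C\log^2N).
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{eq:improved} for any controlled solution, using Kolmogorov's chaining argument. For $j\ge0$, let $A^j$ be a maximal $2^{-j}$-separated subset of $A_N$. It has at most $C4^j$ points, and $A^{j_*}=A_N$ for some $j_*\le C\log N$. Each $a\in A^{j+1}$ has a parent $a^-\in A^j$ with $|a-a^-|\le2^{-j}$. At each time,
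\[
\max_{a\in A_N}\nm{f(a)}\le\sum_{a\in A^0}\nm{f(a)}+\sum_{j<j_*}\Big(\sum_{a\in A^{j+1}}\nm{f(a)-f(a^-)}^2\Big)^{1/2}.
\]
By \eqref{eq:lip}, each term of the sum over $j$ has $L^2_t$ norm at most $C2^j2^{-j}=C$. Since $\nm{\tau_1}_\infty\le C(1+\max_a\nm{f(a)})$, we get
\[
\int\nm{\tau_1}_\infty^2\,dt\le C\log^2N .
\]
Also, by \eqref{eq:interp}, $\nm{\tau_2}_{L^1}^4\le\ep^2Q\nm{X_t}_{H^1}^4\le\ep^2Q\nm{X_{tss}}^2$. Hence $\int\vartheta\,dt\le C\log^2N$, and Lemma \ref{lem:D} and \eqref{eq:H3} give \eqref{eq:improved}.

Let $t_N$ be the supremum of the times $T'\le T$ for which a controlled solution exists on $[0,T']$. It is positive by Lemma \ref{lem:local}. Restart the solution by Lemma \ref{lem:local}, with $\lambda/2$ in place of $\lambda$, at a time within $t_0/2$ of $t_N$. By uniqueness this extends it past $t_N$. Since $\exp(C\log^2N)\ll B$, the extension remains controlled as long as $|X|_\star\ge\lambda$. So either $t_N=T$ or $|X(t_N)|_\star=\lambda$.
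\end{proof}

Define $T^*$ as the supremum of all $T$ such that, for some $\lambda>0$ and all large $N$, a controlled solution $X^N$ exists on $[0,T]$. Proposition \ref{prop:life} and the second bound in \eqref{eq:lip} show that $T^*>0$. We will see that $T^*$ is the maximal time in Theorem \ref{thm:BE}.

\subsection{Energy bound for the difference of two beds}
\begin{proposition}[Stability]\label{prop:stab}
Let $X,X'$ be controlled solutions on $[0,T]$ with $N\le N'\le2N$ filaments. Then
\begin{equation}\label{eq:stab}
\mathsf d(X(a),X'(a'))\le C(|a-a'|+N^{-1/2}),\qquad a\in A_N,\ a'\in A_{N'} .
\end{equation}
Two solutions of \eqref{eq:BE} with initial datum $\Xin$ coincide.
\end{proposition}

\begin{proof}
In the discrete case let $\eta=N^{-1/2}$, and let $\gamma$ be a coupling of $\mu_N$ and $\mu_{N'}$ supported in $\{|a-a'|\le2K\eta\}$. In the continuum case let $\eta=0$, let $\gamma$ be the diagonal coupling of $\rho$ with itself, and read $\beta_N=\beta_{N'}=\beta$. By \eqref{eq:lip}, it suffices to prove $\mathsf d(X(a),X'(a'))\le C\eta$ for $z=(a,a')\in\operatorname{supp}\gamma$. Use the notation of Lemma \ref{lem:two} for each such pair, and put
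\[
w(t)=\eta+\sup_z\sup_{[0,t]}\nm{W_{ss}(z)},\qquad \bar\Lambda^2=\int\Lambda(z)^2\,d\gamma(z).
\]
Then $\nm{W(z)}_\infty\le Cw$ and $\nm{\bar\Lambda}_{L^2_t}\le C$.

\emph{Step 1: the flow difference.} Let $\bar f(a)$ be the conditional mean of $\hat f$ under $\gamma$ given the first label. Write $\hat h(z)=\beta_N\cG_X\bar f(a)+k(z)$, where
\begin{align*}
k(z)={}&\beta_N\int\!\!\int_I\Big[1_{b\ne a}G(X(a,s),X(b,s'))-1_{b'\ne a'}G(X'(a',s),X'(b',s'))\Big]f'(b',s')\,ds'\,d\gamma(b,b')\\
&+(\beta_N-\beta_{N'})\cG_{X'}f'(a')+r(a)-r'(a').
\end{align*}
The second line has norm at most $C\eta$ in $L^2_tL^2_s$. So does the part of the integral where $b=a$ or $b'=a'$. Indeed, that set has measure at most $2\eta^2$, and the logarithm in \eqref{eq:Schur} is square integrable. By \eqref{eq:Gdiff} and \eqref{eq:Schur}, the rest of the integral has $L^2_s$ norm at most
\[
Cw(t)\int_{b\ne a,\,b'\ne a'}\Big(\frac1{|a-b|}+\frac1{|a'-b'|}\Big)\nm{f'(b')}\,d\gamma(b,b').
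\]
Split each of the two terms according to whether the distance is smaller than some $\ell\in(0,1)$. By \eqref{eq:count} and Minkowski's inequality, the near part of the integral has $L^2_t$ norm at most $C\ell$. The far part is at most $2\ell^{-1}\bar\Lambda(t)$. Hence, uniformly in $z$,
\begin{equation}\label{eq:k}
\int_0^t\nm{k(z)}^2\le C\,\Gamma(t),\qquad \Gamma(t)=\eta^2+\ell^2w(t)^2+\ell^{-2}\int_0^t\bar\Lambda^2w^2 ,
\end{equation}
with $C$ independent of $\ell$.

\emph{Step 2: mean square estimate.} Integrate \eqref{eq:two} against $\gamma$. By Lemma \ref{lem:G},
\[
\int\ip{\hat f(z),\cG_X\bar f(a)}\,d\gamma=\ip{\bar f,\cG_X\bar f}_\mu\ge-o(1)\nm{\hat f}_\gamma^2,\qquad \nm{\cG_X\bar f(a)}\le C\nm{\hat f}_\gamma .
\]
Thus the mean-field term may be absorbed, and Young's inequality gives
\[
\frac d{dt}\nm{W_{ss}}_\gamma^2+\frac{c_0}2\nm{\hat f}_\gamma^2\le C\bar\Lambda^2w^2+C\nm k_\gamma^2
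\]
up to a term with time integral at most $\eta^2$. Initially $\nm{W_{ss}(z)}\le C\eta$, so $\int_0^t\nm{\hat f}_\gamma^2\le C\Gamma(t)$.

\emph{Step 3: estimate for each pair.} By Step 2, Lemma \ref{lem:G} and \eqref{eq:k}, we have $\int_0^t\nm{\hat h(z)}^2\le C\Gamma(t)$ for every $z$. Then \eqref{eq:twoG} gives $w(t)^2\le C\Gamma(t)$. Fix $\ell$ so small that the term $\ell^2w^2$ is absorbed. Gr\"onwall's inequality yields $w\le C\eta$. Hence $\Gamma\le C\eta^2$, and \eqref{eq:twoG} gives the claim.
\end{proof}

We now construct the limit. Let $T<T^*$. Every point of $A$ lies within $KN^{-1/2}$ of $A_N$. Applying \eqref{eq:stab} along $N,2N,4N,\dots$ and summing the geometric series, we see that \eqref{eq:stab} holds for all $N'\ge N$. Therefore, if $A_N\ni a_N\to a\in A$, the pairs $(X^N(a_N),f^N(a_N))$ converge in $\mathsf d$ to a limit $(Y(a),f(a))$ which depends only on $a$. The limit is Lipschitz in $a$, satisfies $|Y|_\star\ge\lambda$, and obeys
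\begin{equation}\label{eq:limit}
\mathsf d(X^N(a),Y(a'))\le C(|a-a'|+N^{-1/2}),\qquad a\in A_N,\ a'\in A .
\end{equation}
This gives \eqref{eq:rate}.

Step 1 of the last proof, with a coupling of $\mu_N$ and $\rho$, shows that $h^N(a_N)\to\beta\cG_Yf(a)$ in $L^2_tL^2_s$. By \eqref{eq:taudiff}, $\tau^N_1$ and $n^N$ converge in $L^2_tH^1_s$. We may thus pass to the limit in \eqref{eq:sys}, obtaining $Y_{sss}=\tau Y_s+n$, $Y_{ss}(1)=0$ and $Y_t=\M(Y_s)f+\beta\cG_Yf$. By \eqref{eq:diffsys} and \eqref{eq:taudiff}, $Y$ and $\tau$ are Lipschitz in $a$ with values in $L^2_tH^4_s$ and $L^2_tH^1_s$. Finally, since $|Y|_\star\ge\lambda$, the forcing in \eqref{eq:BE} is a compactly supported function in $L^2_tL^2_x$. The corresponding Stokes flow $U\in L^2_t\dot H^1_0$ satisfies $U(Y)=\beta\cG_Yf$. Thus $Y$ solves \eqref{eq:BE} on $[0,T^*)$, and it is unique by Proposition \ref{prop:stab}.

\subsection{Persistence of separation}
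It remains to show that $T^*$ is determined by $Y$ alone. For this we need convergence in a norm that controls $|\cdot|_\star$.

\begin{lemma}[Lipschitz convergence]\label{lem:lipconv}
If $T<T^*$, then $\sup_{t\le T}\nm{X^N-Y|_{A_N}}_{\rm Lip}\to0$.
\end{lemma}

\begin{proof}
The first term in \eqref{eq:Lip} tends to zero by \eqref{eq:limit}. Suppose the second does not. Then, along a subsequence, there are $a_N\ne b_N$ in $A_N$ such that, with $\delta_N=|a_N-b_N|$, the functions
\[
Z_N=\frac{X^N(a_N)-X^N(b_N)}{\delta_N},\qquad \tilde Z_N=\frac{Y(a_N)-Y(b_N)}{\delta_N}
\]
stay a fixed distance apart in $C(I\times[0,T])$. By \eqref{eq:limit}, $\delta_N\to0$, and we may assume $a_N\to a$. By \eqref{eq:lip}, $Z_N$ is bounded in $L^\infty_tH^2_s\cap H^1_tL^2_s$. Passing to a subsequence, $Z_N\to Z$ in $C_tC^1_s$, and $(f^N(a_N)-f^N(b_N))/\delta_N\rightharpoonup\psi$ in $L^2_tL^2_s$.

We claim that $(h^N(a_N)-h^N(b_N))/\delta_N\to HZ$ in $L^2_tL^2_s$, where
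\[
H(s,t)=\beta\int_A\int_I\nabla_xG(Y(a,s),Y(c,s'))f(c,s')\,ds'\,d\rho(c).
\]
Note that $H\in L^2_tL^2_s$ by \eqref{eq:count} and \eqref{eq:Schur}. The error $e$ in \eqref{eq:J} contributes $O(N^{-1/4})$. Split the remaining integral over $c$ with a continuous cutoff at distance $\ell$ from $a$. As in \eqref{eq:J}, the near parts contribute $O(\ell)+o(1)$ to both sides. In the far part the kernel is smooth, and convergence follows from \eqref{eq:limit} and $\mu_N\rightharpoonup\rho$. Letting $\ell\to0$ proves the claim.

Divide \eqref{eq:diffsys} for this pair of curves by $\delta_N$. The curves $X^N(a_N)$ and $X^N(b_N)$ converge to $Y(a)$ in $\mathsf d$, and $\hat q/\delta_N\to0$. Each product therefore has one strongly convergent factor. Writing $Y,f,n,\tau$ for their values at $a$, we obtain in the limit
\begin{equation}\label{eq:lin}
\begin{gathered}
Z_{sss}=\tau Z_s+\sigma Y_s+\nu,\qquad Z_{ss}(1)=0,\qquad Y_s\cdot Z_s=0,\\
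\nu=\int_s^1(\psi-\nabla g(Y_s)Z_s)\,ds',\qquad \sigma=\cT_Y[\nu]+2\int_s^1Z_{ss}\cdot n\,ds'-Z_s\cdot n,\\
Z_t=\M(Y_s)\psi+(\nabla\M(Y_s)Z_s)f+HZ .
\end{gathered}
\end{equation}
In particular $Z\in L^2_tH^4_s\cap H^1_tL^2_s$. The same argument shows that a subsequence of $\tilde Z_N$ converges to a solution $\tilde Z$ of the same linear system.

The difference $W=Z-\tilde Z$ solves \eqref{eq:lin}. It vanishes at $t=0$, and $W=W_s=0$ at $s=0$. System \eqref{eq:lin} has the form \eqref{eq:diffsys} with $X=X'=Y$ and $\hat h=HW$, the bounds \eqref{eq:taudiff} hold, and differentiating $Y_s\cdot W_s=0$ in time gives \eqref{eq:inext}. The proof of Lemma \ref{lem:two} therefore applies and yields
\[
\frac d{dt}\nm{W_{ss}}^2\le C(\Lambda^2+\nm H^2)\nm{W_{ss}}^2 .
\]
Hence $Z=\tilde Z$, a contradiction.
\end{proof}

By \eqref{eq:Lip}, it follows that $|X^N(t)|_\star=|Y|_{A_N}(t)|_\star+o(1)\ge|Y(t)|_\star-o(1)$ on $[0,T]$.

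Suppose now that $T^*<\infty$ and $|Y|_\star\ge3\lambda$ on $[0,T^*)$ for some $\lambda>0$. Apply Proposition \ref{prop:life} with this $\lambda$ and the horizon $T^*+1$. Let $C$ be the corresponding constant in \eqref{eq:lip}, and choose $\delta<\min(1,T^*)$ with $C(2\delta)^{1/8}<\lambda$. For large $N$ we have $|X^N|_\star\ge2\lambda$ on $[0,T^*-\delta]$, so $t_N\ge T^*+\delta$ by \eqref{eq:lip}. This contradicts the definition of $T^*$.

Thus $\liminf_{t\to T^*}|Y(t)|_\star=0$ if $T^*<\infty$, and by uniqueness $[0,T^*)$ is the maximal interval of existence for \eqref{eq:BE}. The uniqueness statement in Theorem \ref{thm:main} follows from Lemma \ref{lem:unique}, and $X^N$ lies in the stated class by \eqref{eq:improved}.

\subsection{The fluid velocity}
Inextensibility gives $\div(X^N_t\circ\sfs)=X^N_{st}\cdot\nabla\sfs=0$ in $\Sigma$, so $u^N$ is divergence free in all of $\Omega$. By \eqref{eq:Korn}, \eqref{eq:energy} and \eqref{eq:improved}, it is bounded in $L^2_t\dot H^1_0(\Omega)$.

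Let $\varphi\in C_c^\infty(\Omega;\R^3)$ and $v=\int G(\cdot,y)\varphi(y)\,dy$. This field is Lipschitz, so \eqref{eq:replace} applies with $V=v\circ X^N$ and $\Phi=X^N_t$. Together with Proposition \ref{prop:decomp} and \eqref{eq:limit}, this gives, in $L^2(0,T)$,
\[
\int_\Omega u^N\cdot\varphi=\int_\Omega\nabla v:\nabla u^N=\beta_N\ip{f^N,v\circ X^N}_{\mu_N}+o(1)\longrightarrow\beta\ip{f,v\circ Y}_\rho=\int_\Omega U\cdot\varphi .
\]
Hence $u^N\rightharpoonup U$. By Rellich's theorem, for each bounded $\Omega'\subset\Omega$ and $\delta>0$ there are finitely many test functions $\varphi_j$ with
\[
\nm u_{L^2(\Omega')}\le\delta\nm{\nabla u}_{L^2(\Omega)}+\sum_j\Big|\int u\cdot\varphi_j\Big|\qquad\text{for all }u\in\dot H^1_0(\Omega).
\]
So the convergence is strong in $L^2_tL^2_{\rm loc}$. Finally,
\[
\Le^{-1}\int_0^TD=\beta_N\int_0^T\ip{f^N,X^N_t}_{\mu_N}+o(1)\longrightarrow\beta\int_0^T\ip{f,\M(Y_s)f+U(Y)}_\rho ,
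\]
and $\beta\ip{f,U(Y)}_\rho=\int_\Omega2|\mathcal E(U)|^2$. This proves \eqref{eq:diss} and completes the proof of Theorem \ref{thm:main}. \hfill$\square$

\subsection{Global existence}
It remains to prove the last claim of Theorem \ref{thm:BE}. Assume \eqref{eq:small}. The straight bed $Y^0(a,s)=a+se_3$ has $|Y^0|_\star\ge1/\sqrt2$. We work on an interval on which $|Y|_\star\ge1/2$. The constants below depend only on $\beta$ and $\rho$, and time integrals are restricted to this interval.

Each filament satisfies
\[
\frac12\frac d{dt}\nm{Y_{ss}}^2+\ip{f-g(Y_s),\M(Y_s)f+\beta\cG_Yf}=0,\qquad \nm{Y_{ss}}\le2(\nm f+\delta_0),
\]
where the inequality comes from \eqref{eq:tau}. Averaging over $a$ and using Lemma \ref{lem:G} gives
\[
\frac d{dt}\nm{Y_{ss}}_\rho^2+c_0\big(\nm{Y_{ss}}_\rho^2+\nm f_\rho^2\big)\le C\delta_0^2 ,
\]
so $\int_t^{t+1}\nm f_\rho^2\le C\delta_0^2$. For a single filament the same inequality holds with right side $C(\delta_0^2+\nm f_\rho^2)$. Therefore $\nm{Y_{ss}(a)}^2+\int_t^{t+1}\nm{f(a)}^2\le C\delta_0^2$ for all $a$ and $t$.

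For $W=Y(a)-Y(b)$, with $J$ as in \eqref{eq:J}, it follows that $\int_t^{t+1}(\Lambda^2+J^2)\le C\delta_0^2$. By \eqref{eq:diffsys} and \eqref{eq:taudiff}, $\nm{W_{ss}}\le\nm{W_{sss}}\le C(\nm{\hat f}+\Lambda\nm{W_{ss}})$. Then \eqref{eq:two} and \eqref{eq:J} give
\[
\frac d{dt}\nm{W_{ss}}^2+c_0\nm{W_{ss}}^2\le C(\Lambda^2+J^2)\big(\nm{W_{ss}}^2+|a-b|^2\big).
\]
For small $\delta_0$, Gr\"onwall's inequality yields $\nm{W_{ss}}\le C\delta_0|a-b|$ uniformly in time. Hence $\nm{Y-Y^0}_{\rm Lip}\le C\delta_0$ and $|Y|_\star\ge1/\sqrt2-C\delta_0>1/2$. Since $|Y(t)|_\star$ is continuous by \eqref{eq:lip}, this bound holds on all of $[0,T^*)$, and so $T^*=\infty$. This completes the proof of Theorem \ref{thm:BE}. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{AO} D. Albritton and L. Ohm. Rods in flows: the PDE theory of immersed elastic filaments. arXiv:2503.14440, 2025.
\bibitem{Allaire} G. Allaire. Homogenization of the Navier-Stokes equations in open sets perforated with tiny holes I. \emph{Arch. Ration. Mech. Anal.}, 113:209--259, 1991.
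\bibitem{Blake} J. R. Blake. A note on the image system for a stokeslet in a no-slip boundary. \emph{Proc. Cambridge Philos. Soc.}, 70:303--310, 1971.
\bibitem{CM} D. Cioranescu and F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar, Vol. II}. Pitman, 1982.
\bibitem{Galdi} G. P. Galdi. \emph{An introduction to the mathematical theory of the Navier-Stokes equations}. Springer, second edition, 2011.
\bibitem{GH} J. Gray and G. J. Hancock. The propulsion of sea-urchin spermatozoa. \emph{J. Exp. Biol.}, 32:802--814, 1955.
\bibitem{HH1} P. Hadr\'e and R. M. H\"ofer. Homogenization of the Stokes equations with slender bodies. arXiv:2610.31480, 2026.
\bibitem{HH2} P. Hadr\'e and R. M. H\"ofer. Homogenization of the Stokes equations in a domain perforated by a thin truss. arXiv:2610.32804, 2026.
\bibitem{Hauray} M. Hauray. Wasserstein distances for vortices approximation of Euler-type equations. \emph{Math. Models Methods Appl. Sci.}, 19:1357--1384, 2009.
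\bibitem{HMS} R. M. H\"ofer, A. Mecherbet, and R. Schubert. Derivation of the monokinetic Vlasov-Stokes equations. arXiv:2511.14612, 2025.
\bibitem{HPS} R. M. H\"ofer, C. Prange, and F. Sueur. Motion of several slender rigid filaments in a Stokes flow. arXiv:2106.03447, 2021.
\bibitem{KWOC} A. Kent, S. L. Waters, J. Oliver, and S. J. Chapman. A homogenized model of fluid-string interaction. \emph{SIAM J. Appl. Math.}, 83:2118--2143, 2023.
\bibitem{Koiso} N. Koiso. On the motion of a curve towards elastica. In \emph{Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle}. Soc. Math. France, 1996.
\bibitem{MO} Y. Mori and L. Ohm. Well-posedness and applications of classical elastohydrodynamics for a swimming filament. \emph{Nonlinearity}, 36:1799--1839, 2023.
\bibitem{MOS1} Y. Mori, L. Ohm, and D. Spirn. Theoretical justification and error analysis for slender body theory. \emph{Comm. Pure Appl. Math.}, 73:1245--1314, 2020.
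\bibitem{MOS2} Y. Mori, L. Ohm, and D. Spirn. Theoretical justification and error analysis for slender body theory with free ends. \emph{Arch. Ration. Mech. Anal.}, 235:1905--1978, 2020.
\bibitem{Oelz} D. Oelz. On the curve straightening flow of inextensible, open, planar curves. \emph{SeMA J.}, 54:5--24, 2011.
\bibitem{OhmFBP} L. Ohm. The slender body free boundary problem. arXiv:2509.16800, 2025.
\bibitem{Ohm} L. Ohm. A nonlocal curve evolution for an immersed elastic filament: global existence and convergence to resistive force theory. arXiv:2604.09496, 2026.
\bibitem{Swirl} D. B. Stein, G. De Canio, E. Lauga, M. J. Shelley, and R. E. Goldstein. Swirling instability of the microtubule cytoskeleton. \emph{Phys. Rev. Lett.}, 126:028103, 2021.
\bibitem{SS} D. B. Stein and M. J. Shelley. Coarse graining the dynamics of immersed and driven fiber assemblies. \emph{Phys. Rev. Fluids}, 4:073302, 2019.
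\bibitem{Zhou} H. Zhou. Open inextensible filaments in planar Stokes flow: well-posedness, endpoint asymptotics, and straightening. arXiv:2609.10480, 2026.
\end{thebibliography}

\end{document}
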